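\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mv}{\mathbf{v}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SP}{\mathbb{S}^1}

\begin{document}
\title[Symmetry of steady Euler flows in convex rings]{Steady Euler flows without stagnation points inherit every symmetry of a convex ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which symmetries of a planar domain are passed on to the steady Euler flows in it. We prove that between two nested convex curves, a flow without interior stagnation points is invariant under the whole isometry group of the domain. Nothing is assumed about vorticity or stability. The result covers rotations of domains that have no axis of symmetry, where moving planes and symmetrization do not apply. A counterexample shows that convexity cannot be omitted. The same conclusion holds for convex domains with one stagnation point, for free boundaries, for subsonic compressible flows, and for exterior flows with closed streamlines under a decay condition whose exponent is sharp. The proof uses the pressure and the flow direction as coordinates and rests on a monotonicity formula across the isobars.
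\end{abstract}

\maketitle

{\small\noindent{\bf Keywords:} The Euler equation, Convex rings, Rigidity, Symmetry breaking, Hodograph transform.}

\section{Introduction and Main results}

A steady ideal flow in a domain $D\subset\R^2$ is described by a velocity $\mv$ and a pressure $P$ satisfying
\begin{equation}\label{1-1}
\begin{cases}
\mv\cdot\nabla\mv=-\nabla P&\text{in } D,\\
\nabla\cdot\mv=0&\text{in } D,
\end{cases}
\end{equation}
together with the slip condition
\begin{equation}\label{1-2}
\mv\ \text{ is tangent to }\partial D.
\end{equation}
We write $\mv=\nabla^\perp u=(-\partial_2u,\partial_1u)$, where $u$ is the stream function, and call the zeros of $\mv$ stagnation points. A flow is \emph{invariant} under an isometry $g$ of the plane if $g(D)=D$ and $u\circ g=u$. It is \emph{circular} if it is invariant under all rotations about some point.

Much of the rigidity theory for \eqref{1-1} is driven by the following question; see \cite{CDG,HN,WZ1}.

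\smallskip
\emph{Which symmetries of $D$ are forced upon the steady flows in $D$\,?}
\smallskip

Some restriction on the flow is necessary, since a circular annulus carries non-circular flows with stagnation points \cite{HN}. Hamel and Nadirashvili proved the next result under an additional condition on the boundary, and Wang and Zhan removed that condition.

\begin{theorem}[\cite{HN,WZ1}]\label{th0}
Let $D$ be a bounded circular annulus. Every solution $\mv\in C^2(\overline D)$ of \eqref{1-1}--\eqref{1-2} without stagnation points in $D$ is circular.
\end{theorem}

Related theorems are now known for disks \cite{WZ2}, laminar flows \cite{DN}, free boundaries \cite{HN,Ruiz,WZ2,CFZ}, flows of finite energy \cite{DER}, and vorticities of one sign \cite{GPSY,FWXZ}. All of them concern continuous symmetries. Their proofs use moving planes \cite{GNN}, continuous Steiner symmetrization \cite{Brock}, or a comparison with disks. The first two tools can also detect a reflection symmetry. None of them applies to a rotation of a domain that has no axis of symmetry.

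\begin{example}\label{ex1}
For small $\varepsilon>0$, let $\Omega$ be the convex domain with support function $1+\varepsilon(\cos2\theta+\sin4\theta)$, and let $D$ be $\Omega$ minus a small closed disk about the origin. The only nontrivial symmetry of $D$ is $x\mapsto-x$. A flow in $D$ without stagnation points solves an equation $\Delta u+f(u)=0$. However, $f$ is arbitrary and $u$ may have any Morse index, so no uniqueness theorem is available to show that $u$ is even.
\end{example}

By a \emph{convex ring} we mean a set $D=\Omega\setminus K$, where $\Omega$ is a bounded convex domain, $K\subset\Omega$ is a compact convex set with nonempty interior, and both boundaries are smooth. Their curvature may vanish. Our main result answers the question above for flows without stagnation points in these domains.

\begin{theorem}\label{th1}
Let $D$ be a convex ring and let $\mv\in C^2(\overline D)$ solve \eqref{1-1}--\eqref{1-2}. If $|\mv|>0$ in $D$, then the flow is invariant under every isometry that maps $D$ onto itself.
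\end{theorem}

Theorem \ref{th0} is the case of two concentric disks. The absence of stagnation points does not suffice by itself.

\begin{theorem}\label{th2}
There are a smooth bounded doubly connected domain $D=-D$ and a solution $\mv\in C^\infty(\overline D)$ of \eqref{1-1}--\eqref{1-2}, with $|\mv|>0$ in $\overline D$, that is not invariant under $x\mapsto-x$.
\end{theorem}

Both boundary curves are non-convex in our example. We do not decide what happens when exactly one of them is convex.

We obtain Theorem \ref{th1} from a statement that also allows free boundaries and exterior domains. Call a component of $\partial D$ \emph{free} if $P$ is constant on it. No regularity is asked of such a component, and it may be a point. Call a component a \emph{convex wall} if it is a smooth closed convex curve and $\mv$ is $C^2$ up to it.

\begin{theorem}\label{th3}
Let $D=\Omega\setminus K$ be doubly connected, where $K\subset\Omega$ is compact and connected and $\Omega$ is either a bounded simply connected domain or $\R^2$. Let $\mv=\nabla^\perp u\in C^2(D)$ be a bounded solution of \eqref{1-1} with $|\mv|>0$ in $D$. Suppose that $u,P\in C(\overline D)$, that $u$ is constant on each component of $\partial D$, and that each component is free or a convex wall. If $\Omega=\R^2$, suppose also that all streamlines in $D$ are closed and that
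\begin{equation}\label{1-3}
|\mv(x)|=O(|x|^{-\sigma})\quad\text{as }|x|\to\infty,\qquad\text{for some }\sigma>1/2.
\end{equation}
If all components of $\partial D$ are free, then the flow is circular. Otherwise it is invariant under every isometry that preserves each component which is not free.
\end{theorem}

Versions of the first alternative are known; see \cite{HN,Ruiz,WZ2,DN}. In the second alternative, the symmetry of a free boundary is part of the conclusion. The exponent in \eqref{1-3} is sharp, as one of the homogeneous flows of \cite{LS} shows.

\begin{example}\label{ex2}
For $0<\varepsilon<1$ put $u=(|x|+\varepsilon x_1)^{1/2}$ and $D=\{u>1\}$. Then $\Delta u=(1-\varepsilon^2)/(4u^3)$, so $\nabla^\perp u$ solves \eqref{1-1}--\eqref{1-2}, with $P=-1/(4|x|)$. It has no stagnation point and is $O(|x|^{-1/2})$. The streamlines are homothetic ellipses with a focus at the origin. Hence $D$ is symmetric about the center of the ellipse $\partial D$, but the flow is not.
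\end{example}

\begin{corollary}\label{cor}
Let $\Omega\subset\R^2$ be a smooth bounded convex domain. In each of the following cases, $u$ is invariant under every isometry of $\Omega$.
\begin{itemize}
\item[(1)] $\nabla^\perp u\in C^2(\overline\Omega)$ solves \eqref{1-1}--\eqref{1-2} and has exactly one stagnation point in $\Omega$.
\item[(2)] $\partial\Omega$ has positive curvature, $f\ge0$ is smooth, and $u$ is a positive semi-stable classical solution of $\Delta u+f(u)=0$ with $u=0$ on $\partial\Omega$.
\item[(3)] (Hollow vortices.) $D=\Omega\setminus K$ is doubly connected, $u\in C^1(\overline D)$ is harmonic, $u=0$ on $\partial\Omega$, and on $\partial K$ we have $u=1$ and $|\nabla u|$ is constant.
\end{itemize}
\end{corollary}

For $f(u)=u^p$, invariance also follows from the recent uniqueness theorems \cite{BCDT,CLPZZ}. Our method does not go through uniqueness, and it applies to gases as well.

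\begin{theorem}\label{th4}
Let $D$ be a convex ring and $\gamma>1$. Let $\mv$ and positive functions $\varrho,S$ be of class $C^2(\overline D)$, and suppose that they satisfy \eqref{1-2} and
\[
\nabla\cdot(\varrho\mv)=0,\qquad \varrho\,\mv\cdot\nabla\mv=-\nabla P,\qquad \mv\cdot\nabla S=0,\qquad P=S\varrho^\gamma .
\]
If $0<|\mv|^2<\gamma P/\varrho$ in $\overline D$, then $\varrho$, $S$ and the stream function of $\varrho\mv$ are invariant under every isometry of $D$.
\end{theorem}

Several ideas in the proof have earlier sources. The elliptic equation for the flow direction was exploited in \cite{HN2}. Its conjugacy to the pressure, and the turning of the velocity along isobars, are used in \cite{GLXX}. For potential flows, Brezis and Stampacchia \cite{BS} found that a convex profile becomes an obstacle in the hodograph plane. Our use of Wirtinger's inequality for a generalized support function is modelled on Hurwitz's proof of the isoperimetric inequality. Theorem \ref{th1} also has an analogue for minimal annuli spanning two convex curves, due to Meeks and White \cite{MW}. The main new ingredients are the system \eqref{2-3}, valid for arbitrary vorticity, and the monotonicity formula \eqref{2-7}.

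Theorem \ref{th3} and its consequences are proved in Section \ref{s2}, Theorem \ref{th2} in Section \ref{s3}, and Theorem \ref{th4} in Section \ref{s4}.

\section{Proofs of Theorems \ref{th1} and \ref{th3}}\label{s2}

The argument has two parts. First, a point of $D$ is determined by the pressure and the flow direction there. In these coordinates the Euler equations are monotone, except for the mean value in the angle. Second, a flow and its image under an isometry have the same mean value, so the exception disappears when we compare them. The first part is carried out in Propositions \ref{p-1} and \ref{p-2}, which follow the main proof.

\smallskip
\noindent\emph{Proof of Theorem \ref{th3}:}
From now on, a \emph{wall} is a component of $\partial D$ that is not free.

Suppose first that $\Omega$ is bounded. As $u$ has no critical point, its values in $D$ lie strictly between its two boundary values. After a change of sign, $u:D\to(\alpha,\beta)$ is a proper submersion with $u=\beta$ on $\partial K$. Its fibres are connected because $D$ is. Each is therefore a Jordan curve, and it encloses $K$, since otherwise it would enclose a critical point. If $\Omega=\R^2$, the closed streamlines enclose $K$ for the same reason. They are thus nested, and the same description holds with $\alpha\ge-\infty$.

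Set
\[
q=|\mv|,\qquad n=-\frac{\nabla u}{|\nabla u|}=(\cos\theta,\sin\theta),\qquad \tau=n^\perp=(-\sin\theta,\cos\theta).
\]
Bernoulli's law gives $P+q^2/2=B(u)$, where $B$ is continuous on $(\alpha,\beta)$ and up to the values of $u$ on the walls. With $b(s,c)=\sqrt{2(B(s)-c)}$ we have
\begin{equation}\label{2-1}
q=b(u,P),\qquad b_c(u,P)=-\frac1{|\nabla u|},\qquad b_{cc}<0\ \text{ where }b>0 .
\end{equation}

\emph{Step 1. New coordinates.}
By Proposition \ref{p-1}, $I=P(D)$ is an open interval $(c_-,c_+)$, and $n$ extends continuously to the walls. For $c\in I$ and $e\in\SP$ define
\begin{gather*}
\Gamma_c=\{x\in D:P=c\}\cup\{x\in\text{outer wall}:P\le c\}\cup\{x\in\text{inner wall}:P\ge c\},\\
X(c,e)=\{x\in\Gamma_c:n(x)=e\}.
\end{gather*}
Terms that refer to a missing wall are omitted, and we identify $e$ with its angle $\theta$. By Proposition \ref{p-1}, $X(c,e)$ is either one point of $D$ or a nonempty subset of one wall. Moreover,
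\[
\phi(c,e)=u(X(c,e))\qquad\text{and}\qquad X(c,e)\cdot e
\]
are single-valued and continuous. Except for countably many $e$, the set $X(c,e)$ is a single point that depends continuously on $c$.

Let $\mu_c$ be the image under $n$ of the measure $(c-P)\,d\mathcal H^1$ on $\Gamma_c\cap\partial D$. This is a signed measure on $\SP$, continuous in $c$ in total variation, and
\begin{equation}\label{2-2}
\mu_c^+\text{ is carried by }\{\phi(c,\cdot)=\alpha\},\qquad
\mu_c^-\text{ is carried by }\{\phi(c,\cdot)=\beta\}.
\end{equation}

Put $I'=I\setminus\{B(\beta)\}$ if $\partial K$ is a wall, and $I'=I$ otherwise. For $c\in I'$ we have $B>c$ on the compact interval $\phi(c,\SP)$. Indeed, at an interior level this is the inequality $q>0$. At the level $\beta$ we have $B(\beta)\ge P\ge c$ and $B(\beta)\ne c$. At the level $\alpha$ we have $B(\alpha)\ge c_+$, by Proposition \ref{p-1}(4). So near any $c_0\in I'$ we may fix $s_0\in\phi(c_0,\SP)$ and define
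\[
A(s,c)=\int_{s_0}^s b(t,c)\,dt,\qquad
U=X\cdot e-A_c(\phi,c),\qquad
m_c=\mu_c-A(\phi,c)\,d\theta .
\]
Here $A_c$ is the partial derivative in the second argument. Proposition \ref{p-2} gives
\begin{equation}\label{2-3}
\partial_\theta U=X\cdot e^\perp,\qquad
\partial_cU=-A_{cc}(\phi,c),\qquad
\partial_cm_c=U+\partial_\theta^2U .
\end{equation}

\emph{Step 2. The monotonicity formula.}
If there is a wall, let $g$ be an isometry that preserves each wall. It fixes the centroid of the region enclosed by a wall, and we take that point as the origin. If there is no wall, let $g$ be a rotation about the origin by an irrational multiple of $\pi$. In both cases $g\in O(2)$. Write $\phi^g(c,e)=\phi(c,ge)$, define $U^g$, $\mu_c^g$ and $m_c^g$ by the same pull-back, and put $X^g(c,e)=g^{-1}X(c,ge)$. Let
\[
W=U-U^g,\qquad M_c=m_c-m_c^g .
\]
A change of $s_0$ adds functions of $c$ alone to $A$ and $U$, so $W$ and $M_c$ do not depend on $s_0$. Since $g$ preserves $d\theta$, we have
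\begin{equation}\label{2-4}
\int_{\SP}W\,d\theta=0,\qquad \partial_\theta W=(X-X^g)\cdot e^\perp ,
\end{equation}
and
\begin{equation}\label{2-5}
M_c=\mu_c-\mu_c^g-\Big(\int_{\phi^g}^{\phi}b(s,c)\,ds\Big)d\theta .
\end{equation}
These formulas define $W$ and $M_c$ for every $c\in I$. They show that $W$ is continuous in $c$ with values in $H^1(\SP)$, and that $M_c$ is continuous in total variation. On $I'$, \eqref{2-3} yields
\begin{equation}\label{2-6}
\partial_cW=\int_{\phi^g}^{\phi}|b_{cc}(s,c)|\,ds,\qquad \partial_cM_c=W+\partial_\theta^2W .
\end{equation}

Consider the continuous function
\[
E(c)=-\int_{\SP}W(c,\cdot)\,dM_c,\qquad c\in I.
\]
By density we may test the second equation in \eqref{2-6} with $W(c,\cdot)\in H^1(\SP)$. This gives
\begin{align*}
E(c')-E(c)={}&-\int_{\SP}\big(W(c')-W(c)\big)\,dM_{c'}\\
&+\int_c^{c'}\!\!\int_{\SP}\big(\partial_\theta W(c)\,\partial_\theta W(r)-W(c)W(r)\big)\,d\theta\,dr .
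\end{align*}
Hence $E$ is differentiable on $I'$, and
\begin{equation}\label{2-7}
\begin{split}
E'(c)={}&\int_{\SP}\big((\partial_\theta W)^2-W^2\big)\,d\theta
+\int_{\SP}\Big(\int_{\phi^g}^{\phi}b\,ds\Big)\Big(\int_{\phi^g}^{\phi}|b_{cc}|\,ds\Big)d\theta\\
&-\int_{\SP}\partial_cW\,d\mu_c+\int_{\SP}\partial_cW\,d\mu_c^g .
\end{split}
\end{equation}
All four terms are nonnegative. For the first, this is Wirtinger's inequality, which applies by \eqref{2-4}. In the second, both factors have the sign of $\phi-\phi^g$. For the third, use \eqref{2-2}: we have $\partial_cW\le0$ where $\phi=\alpha$, and $\partial_cW\ge0$ where $\phi=\beta$. The fourth is treated in the same way. Thus $E$ is nondecreasing on $I$.

\emph{Step 3. $E$ vanishes identically.}
By Proposition \ref{p-1}(4), $\Gamma_c$ approaches the inner end of $D$ as $c\to c_-$ and the outer end as $c\to c_+$. We claim that $E(c)\to0$ at each end that is a component of $\partial D$. Near such an end, $W$ and the total variation $\|M_c\|$ are bounded.

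If the component is free, then $\mu_c=0$ for $c$ close to the endpoint. The oscillation of $\phi(c,\cdot)$ tends to zero, and $b(s,c)\le\sup q$ for $s$ between its extreme values. So $\|M_c\|\to0$ by \eqref{2-5}.

If the component is a wall, then for almost every $e$ the point $X(c,e)$ tends to the unique point of the wall with normal $e$. Since $g$ preserves the wall, $X^g(c,e)$ has the same limit. So $W\to0$ uniformly by \eqref{2-4}. The claim follows, and it gives $E\equiv0$ when $\Omega$ is bounded.

Now let $\Omega=\R^2$. The inner end gives $E\ge0$. For large $r$ put $\ell(r)=\min_{|x|=r}u$. Then $\ell$ decreases to $\alpha$, $|\ell'|\le Cr^{-\sigma}$ almost everywhere, and the streamline $\{u=\ell(r)\}$ lies in $\{|x|\ge r\}$. For $c$ so close to $c_+$ that $\phi(c,\cdot)\le\ell(R)$, we obtain
\[
\|M_c\|\le2\pi\int_\alpha^{\ell(R)}\max_{\{u=s\}}q\;ds\le C\int_R^\infty r^{-2\sigma}\,dr .
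\]
Hence $\|M_c\|\to0$ as $c\to c_+$.

Let $\widehat M_k(c)=\int e^{-ik\theta}dM_c$ and $\widehat W_k(c)=\int e^{-ik\theta}W\,d\theta$. By \eqref{2-6}, $\widehat M_k'=(1-k^2)\widehat W_k$. So $\widehat M_0$ and $\widehat M_{\pm1}$ are constant, and therefore zero. By Parseval's formula,
\[
Q(c)=\sum_{|k|\ge2}\frac{|\widehat M_k(c)|^2}{k^2-1}
\qquad\text{satisfies}\qquad Q(c')-Q(c)=4\pi\int_c^{c'}E(r)\,dr .
\]
The series involved converge absolutely, since $W\in C(I;H^1)$. Thus $Q$ is nonnegative, nondecreasing, and tends to zero at $c_+$. Hence $Q\equiv0$, and again $E\equiv0$.

\emph{Step 4. Conclusion.}
Each term in \eqref{2-7} vanishes. The second gives $\phi=\phi^g$, so $W$ is independent of $c$ by \eqref{2-6}. Equality in Wirtinger's inequality then gives $W=a\cdot e$ for a fixed $a\in\R^2$. If there is a wall, then $a=0$, because $W\to0$ at that end.

Since $\phi=\phi^g$, the definition of $U$ gives $W=(X-X^g)\cdot e$. Together with \eqref{2-4}, this shows that $X-X^g=a$ wherever $\alpha<\phi<\beta$. In other words, the isometry $Tx=g(x-a)$ sends $X(c,e)$ to $X(c,ge)$. Every $x\in D$ equals $X(P(x),n(x))$. Therefore
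\[
T(D)=D,\qquad u\circ T=u,\qquad P\circ T=P .
\]
If there is a wall, then $T=g$. If there is none, $T$ is an irrational rotation about some point, and $u$ is radial about that point by continuity. \qed

\medskip
\noindent\emph{Proof of Theorem \ref{th1} and Corollary \ref{cor}:}
In Theorem \ref{th1}, condition \eqref{1-2} provides a stream function that is constant on each boundary curve, so Theorem \ref{th3} applies. If both curves happen to be free, the flow is circular and $D$ is an annulus with the same center, so the conclusion holds in that case too.

For (1), apply Theorem \ref{th3} in the same way, with $K$ the stagnation point. Under the assumptions of (2), $u$ has exactly one critical point by the theorem of Cabr\'e and Chanillo \cite{CC}, so (1) applies. In (3), $u$ has no critical point in $D$, as one sees by mapping $D$ conformally onto a circular annulus. The pressure $P=-|\nabla u|^2/2$ is constant on $\partial K$, which is therefore free. \qed

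\medskip
It remains to prove the two results quoted in Step 1. We keep the assumptions of Theorem \ref{th3} and the notation above. The first result describes the isobars.

\begin{proposition}\label{p-1}
The following statements hold.
\begin{itemize}
\item[(1)] The field $n$ extends continuously to each wall, where it equals the outer normal of the convex region enclosed by that wall.
\item[(2)] $I=P(D)$ is an open interval. For almost every $c\in I$, $\Gamma_c$ is a piecewise $C^1$ Jordan curve. Along it, $\theta$ is nondecreasing, is strictly increasing on $\Gamma_c\cap D$, and gains exactly $2\pi$.
\item[(3)] For every $(c,e)\in I\times\SP$, the set $X(c,e)$ is one point of $D$ or a nonempty subset of one wall. The functions $\phi$ and $X\cdot e$ are continuous. If $e$ is not the normal of a segment in a wall, then $X(c,e)$ is one point, depending continuously on $c$.
\item[(4)] $\phi(c,\cdot)\to\beta$ as $c\to c_-$ and $\phi(c,\cdot)\to\alpha$ as $c\to c_+$, uniformly on $\SP$. If $\partial\Omega$ is a wall, then $c_+\le B(\alpha)$.
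\end{itemize}
\end{proposition}

\begin{proof}
(1) Only stagnation points on a wall need an argument. Since the wall is not free, $\mv\ne0$ at some point of it. The vorticity is constant on streamlines, so $\Delta u=-f(u)$. Reading this relation along a transversal through that point, we see that $f$ is $C^1$ up to the wall value $u_*$.

Let $w=|u-u_*|$. Then $\Delta w$ is constant on the wall. If this constant is nonpositive, then $\Delta w\le Cw$ near the wall, and Hopf's lemma excludes stagnation points on it. Suppose that the constant is positive, and let $x_0$ be a stagnation point on the wall. Use as coordinates the arclength $s$ and the distance $d$ to the wall. On the wall we have $w_s=0$ and $w_d\ge0$. Hence $w_{sd}(x_0)=0$ and $w_{dd}(x_0)=\Delta w(x_0)>0$. As $x\to x_0$, this gives $w_s=o(d)$ and $w_d\ge d/C$. So $n$ is continuous at $x_0$.

(2) Write $\mv=-q\tau$. Incompressibility reads $\partial_\tau q=q\,\partial_n\theta$, and the momentum equation becomes
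\begin{equation}\label{2-8}
\partial_nP=q^2\,\partial_\tau\theta,\qquad \partial_\tau P=-q^2\,\partial_n\theta .
\end{equation}
Thus $P+i\theta$ is locally quasiregular in $D$, with Jacobian $q^2|\nabla\theta|^2$. It is not constant, because $n$ turns once along each streamline. Nonconstant planar quasiregular maps are open and discrete \cite[Section 5.5]{AIM}. Hence $(P,n):D\to\R\times\SP$ is open, and so is $I$.

If $\Omega=\R^2$, then $P$ has a limit in $[-\infty,+\infty]$ at infinity. Indeed, $P$ has no local maximum, so $s\mapsto\max_{\{u=s\}}P$ is quasiconvex and hence monotone near $\alpha$. Also, the oscillation of $P=B(s)-q^2/2$ on $\{u=s\}$ tends to zero. We regard infinity as a free end.

Call $c\in I$ \emph{regular} if it is a regular value of $P$ in $D$ and on each wall, and differs from the pressure at the free ends. Almost every $c$ is regular by Sard's theorem. Fix such a $c$. At each free end, cut $D$ along a streamline so close to that end that $P\ne c$ on the closed part removed. Call the resulting domain $D'=\Omega'\setminus K'$, and put
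\[
G=K'\cup\{x\in\overline{D'}:P(x)\le c\}.
\]
The boundary of $G$ consists of finitely many disjoint piecewise $C^1$ Jordan curves, which we orient with $G$ on the left. As $n$ is continuous in $\overline{D'}$, its degrees along these curves add up to its degree along $\partial K'$, which is $1$.

Along an arc of $\{P=c\}$, the angle $\theta$ increases strictly, since the Jacobian of $(P,\theta)$ is positive there. Arcs of either wall are traversed counterclockwise, so $\theta$ is nondecreasing along them by convexity. A curve that contains no arc of $\{P=c\}$ is a whole component of $\partial D'$ and has degree $1$. Every curve therefore has degree at least $1$, and there is exactly one curve. Since $c\in P(D)$, it contains an arc of $\{P=c\}$, and it equals $\Gamma_c$. This proves (2).

We have also shown that no whole component of $\partial D'$ belongs to $\partial G$. Since this holds for almost every $c\in I$, the pressure equals $c_+$ at a free outer end and $c_-$ at a free inner end.

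(3) By the last remark, the set $\{(c,x):c\in J,\ x\in\Gamma_c\}$ is compact and avoids the free components, for every compact $J\subset I$. So $X$ has a closed graph and is locally bounded. By (2), it is nonempty for regular $c$, and hence for all $c$.

For regular $c$, (2) shows that a point of $D$ in $X(c,e)$ is its only element. We extend this to all $c$. By openness, a point of $D$ in $X(c,e)$ gives nearby points of $D$ in $X(c',e)$ for all $c'$ close to $c$. A point of the outer wall in $X(c,e)$ stays in $X(c',e)$ for $c'>c$, and a point of the inner wall stays in it for $c'<c$. Choosing a regular $c'$ on the appropriate side, we see that a point of $D$ excludes every other point.

The set $X(c,e)$ cannot meet both walls. If it did, $X(c',e)$ would meet a wall for every $c'\in I$, and $n$ would omit the value $e$ in $D$. But $n$ takes all values on each streamline.

On a convex wall, $\{n=e\}$ is a point or a segment perpendicular to $e$. Thus $\phi$ and $X\cdot e$ are single-valued. The continuity statements follow from the closed graph.

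(4) Let $c_j\to c_+$ and $x_j\in\Gamma_{c_j}$. A limit point $x$ of $(x_j)$ cannot lie in $D$, where $P<c_+$, or on a free inner component, where $P=c_-$. If $x$ lay on the inner wall, then $P(x)\ge c_+$, so $x\in\Gamma_c$ for all $c\in I$. Then $n$ would omit the value $n(x)$ in $D$, which is impossible. Hence $u(x_j)\to\alpha$. The limit $c\to c_-$ is handled in the same way. Finally, if $\partial\Omega$ is a wall, we choose $x_j\in\Gamma_{c_j}\cap D$ and get $c_j\le B(u(x_j))\to B(\alpha)$.
\end{proof}

The second result expresses the Euler equations in the coordinates $(c,\theta)$.

\begin{proposition}\label{p-2}
Near every $c_0\in I'$, the function $U$ is Lipschitz in $\theta$ and $C^1$ in $c$, and \eqref{2-3} holds. The first identity holds for every $c$ and almost every $\theta$, the second everywhere, and the third in the sense of distributions.
\end{proposition}

\begin{proof}
The equation $\nabla\cdot(\mv\otimes\mv+P\,\mathrm{Id})=0$ says that the $\R^2$-valued form $-P\,dx+q\,n\,du$ is closed. Pass to the universal cover of the union of $D$ and its walls. There $\theta$ is real-valued, and there is a $C^1$ map $y$ with
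\begin{equation}\label{2-9}
dy=-P\,dx+q\,n\,du .
\end{equation}
For $x$ in the lift of $\Gamma_c$ with angle $\theta\in\R$, set
\[
Z=y+cx-A(u,c)\,n,\qquad N(c,\theta)=Z\cdot n .
\]
On a segment of a wall, $(y+cx)\cdot n$ is constant by \eqref{2-9}. So $N$ is single-valued, and it is continuous by Proposition \ref{p-1}(3). We shall use that $n\cdot dx=b_c(u,P)\,du$ in $D$, by \eqref{2-1}.

\emph{Derivatives in $\theta$.} Let $c$ be regular. On $\Gamma_c\cap D$ we have $P=c$ and $q=b(u,c)$. On the wall arcs we have $du=0$ and $dx=\tau\,d\mathcal H^1$. In both cases, along $\Gamma_c$,
\[
dU=x\cdot\tau\,d\theta,\qquad dZ=\tau\,\big((c-P)\,d\mathcal H^1-A\,d\theta\big).
\]
The first relation is $\partial_\theta U=X\cdot e^\perp$. The second gives
\[
dN=Z\cdot\tau\,d\theta,\qquad d(Z\cdot\tau)=(c-P)\,d\mathcal H^1-A\,d\theta-N\,d\theta .
\]
Since $\theta$ is monotone along $\Gamma_c$, this means that
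\begin{equation}\label{2-10}
N+\partial_\theta^2N=m_c
\end{equation}
in the sense of distributions. Both conclusions pass to every $c$ by continuity and dominated convergence.

\emph{Derivatives in $c$.} We claim that
\begin{equation}\label{2-11}
\partial_cN=U,\qquad \partial_cU=-A_{cc}(\phi,c).
\end{equation}
All functions involved are continuous. It is therefore enough to prove the integrated identities for a dense set of directions, and by Sard's theorem we may take $e$ to be a regular value of $n|_D$.

The values of $c$ split into at most three consecutive intervals, on which $X(c,e)$ lies in the inner wall, in $D$, and in the outer wall. On the first and the last we may keep the point $x\in X(c,e)$ fixed, and \eqref{2-11} is immediate. On the middle interval, the Jacobian of $(P,\theta)$ at $X(c,e)$ does not vanish. So $c\mapsto X(c,e)$ is a $C^1$ curve on which $P=c$ and $n=e$. Along it,
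\begin{align*}
dN&=(q-b)\,du+(x\cdot n-A_c)\,dc=U\,dc,\\
dU&=n\cdot dx-b_c\,du-A_{cc}\,dc=-A_{cc}\,dc .
\end{align*}
This proves \eqref{2-11}. Differentiating \eqref{2-10} in $c$ gives the last identity in \eqref{2-3}.
\end{proof}

\begin{remark}
In Theorem \ref{th3} and Corollary \ref{cor}(1), $\Omega$ may also be a convex polygon, such as a parallelogram. We then ask that $\mv$ be continuous up to $\partial\Omega$, and $C^2$ and nonzero up to the open sides. At the vertices $\mv=0$ and $P=B(\alpha)$. In the proof of Proposition \ref{p-1}(2), the set $G$ avoids the vertices if $c<B(\alpha)$. If $c>B(\alpha)$, we cut along a streamline as at a free end, and find that $c\notin I$. So $c_+=B(\alpha)$, and Steps 1 and 2 are unchanged. For $c$ close to $c_+$, the measures $\mu_c$ and $\mu_c^g$ are carried by the normals of the sides, and $W$ vanishes at these normals. This gives $E(c)\to0$ in Step 3 and $a=0$ in Step 4.
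\end{remark}

\section{Proof of Theorem \ref{th2}}\label{s3}

We construct an even solution of $\Delta w+k^2w=0$ without critical points in a thin ring bounded by two of its level curves. The ring contains two circular bends of angle greater than $\pi$, which a convex ring cannot do. These bends allow $k^2$ to be a Dirichlet eigenvalue with an odd eigenfunction.

\smallskip
\noindent\emph{Proof of Theorem \ref{th2}:}
Let $\Sigma=-\Sigma$ be a smooth dumbbell-shaped Jordan curve. We choose it to contain a closed arc $\Sigma_1$ of a unit circle, of length greater than $3\pi/2$ and disjoint from $-\Sigma_1$. Let $\Sigma_0$ be a closed subarc of length $3\pi/2$ in the interior of $\Sigma_1$. Fix a smooth even function $\chi:\Sigma\to[0,1]$ that vanishes on $\pm\Sigma_0$ and equals $1$ outside $\pm\Sigma_1$, and put $\eta=\chi^8$. Below, $k$ is large and all constants are independent of $k$.

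\emph{Step 1. An even solution.}
Near $\Sigma$ we use the arclength $s$ and the signed distance $z/k$, with $|z|\le4$. We choose the sign so that the curvature $\kappa$ equals $1$ on $\Sigma_1$. With $j=1+\kappa(s)z/k$,
\[
k^{-2}\Delta+1=\partial_z^2+1+\frac{\kappa}{kj}\,\partial_z+\frac1{k^2j}\,\partial_s\frac1j\,\partial_s .
\]
Expanding in $1/k$ gives a formal solution $\sum_i k^{-i}w_i(s,z)$ with $w_0=(1+\eta(s))\sin z$. For $i\ge1$, the function $w_i$ solves an equation $\partial_z^2w_i+w_i=h_i$ with zero Cauchy data at $z=0$, where $h_i$ is determined by the earlier terms. Each $w_i$ is smooth and even in $x$. It depends linearly on $1+\eta$ and involves at most $i$ derivatives of $\eta$.

Truncate the sum at $i=11$. Applying $\Delta+k^2$ leaves an error that is $O(k^{-8})$ in the Cartesian $C^2$ norm. Multiply the error by a smooth function of $z$ that equals $1$ for $|z|\le3$ and has support in $|z|<4$. Convolve the product with the real fundamental solution $\frac14Y_0(k|x|)$, whose $L^1$ norm on bounded sets is bounded in $k$, and subtract the result from the truncated sum. We obtain a smooth even solution $w$ of $\Delta w+k^2w=0$ in $\{|z|<3\}$ with
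\begin{equation}\label{3-1}
w=\sum_{i=0}^8k^{-i}w_i+O(k^{-8})\qquad\text{in $C^2$ with respect to $(s,z)$}.
\end{equation}

\emph{Step 2. Rings without critical points.}
Let $R(z)$ solve
\[
R''+\frac{R'}{k+z}+R=0,\qquad R(0)=0,\quad R'(0)=1 .
\]
Over $\Sigma_1$, this is a solution of $\Delta R+k^2R=0$ that is radial about the center of the circle. It equals $\sin z+O(1/k)$ in $C^2$, so it has critical points $z_\pm=\pm\pi/2+O(1/k)$.

For $l\le i\le8$ we have $|\eta^{(l)}|\le C\chi^{8-i}$. By \eqref{3-1}, linearity and Young's inequality, over $\pm\Sigma_1$ we get
\[
|w-R-\eta\sin z|\le C\sum_{i=1}^8k^{-i}\chi^{8-i}\le\frac\eta2+Ck^{-8}.
\]
Elsewhere $w=2\sin z+O(1/k)$. Hence, for every $s$,
\begin{equation}\label{3-2}
w(s,z_+)\ge R(z_+)-Ck^{-8},\qquad w(s,z_-)\le R(z_-)+Ck^{-8}.
\end{equation}

By \eqref{3-1}, $w(s,\cdot)$ has exactly two critical points in $[-2,2]$. They are its minimum and its maximum there, and $\partial_zw>0$ between them. For $0<\lambda\le1$, let $D_\lambda$ consist of the points between them at which
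\[
\lambda\big(R(z_-)+k^{-6}\big)<w<\lambda\big(R(z_+)-k^{-6}\big).
\]
By \eqref{3-2}, $D_\lambda=-D_\lambda$ is the region between two smooth graphs over $\Sigma$. The function $w$ is constant on each graph, and $\nabla w\ne0$ in $\overline{D_\lambda}$.

\emph{Step 3. An odd eigenfunction.}
Let $(r,\vartheta)$ be polar coordinates about the center of the circle, so that $r=1+z/k$ and $\Sigma_0$ corresponds to $0\le\vartheta\le3\pi/2$. Regarded as a function of $r$, $\zeta=R'(z)$ satisfies
\[
-\zeta_{rr}-\frac{\zeta_r}{r}+\frac{\zeta}{r^2}=k^2\zeta,
\]
and it vanishes at $z=z_\pm$. On the sector $\{z_-<z<z_+,\ 0<\vartheta<3\pi/2\}$, the function $\zeta\sin(2\vartheta/3)$ therefore has zero boundary values and Rayleigh quotient
\[
k^2-\Big(1-\frac49\Big)+O(1/k).
\]

Over $\Sigma_0$ we have $w=R+O(k^{-8})$ in $C^2$, and $R''(z_\pm)=\mp1+O(1/k)$. So $D_1$ contains the part of this sector where $z_-+2k^{-3}<z<z_+-2k^{-3}$. Compress the test function affinely in $z$ to fit this part. Its Rayleigh quotient is multiplied by $1+O(k^{-3})$ and so remains below $k^2$ for large $k$. Fix such a $k$, and extend the test function oddly in $x$.

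Let $\nu(\lambda)$ be the lowest Dirichlet eigenvalue of $D_\lambda$ among odd functions. We have shown that $\nu(1)<k^2$. The function $\nu$ is continuous, and $\nu(\lambda)\to\infty$ as $\lambda\to0$, because the width of $D_\lambda$ tends to zero. Hence $\nu(\lambda)=k^2$ for some $\lambda$. Let $\varphi$ be a corresponding odd eigenfunction, and set
\[
D=D_\lambda,\qquad u=w+\varepsilon\varphi .
\]
Then $\Delta u+k^2u=0$, and $u$ is constant on each boundary curve. So $\mv=\nabla^\perp u$ solves \eqref{1-1}--\eqref{1-2} with $P=-(|\nabla u|^2+k^2u^2)/2$. For small $\varepsilon\ne0$ it has no zero in $\overline D$, and $u$ is not even. \qed

\section{Proof of Theorem \ref{th4}}\label{s4}

\noindent\emph{Proof of Theorem \ref{th4}:}
Write $\varrho\mv=\nabla^\perp u$, and define $q$, $n$, $\tau$ and $\theta$ as in Section \ref{s2}. Since $\mv\ne0$ in $\overline D$, Proposition \ref{p-1}(1) is immediate. The rest of Section \ref{s2} uses the equations only through \eqref{2-1}, the quasiregularity of $P+i\theta$, and \eqref{2-9}. We check these three facts.

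Both $S$ and $B=q^2/2+\gamma P/((\gamma-1)\varrho)$ are functions of $u$. Put
\[
\rho(s,c)=\Big(\frac{c}{S(s)}\Big)^{1/\gamma},\qquad
b(s,c)^2=2B(s)-\frac{2\gamma c}{(\gamma-1)\rho(s,c)},\qquad
\mathrm{Ma}^2=\frac{\rho b^2}{\gamma c}.
\]
Then $\varrho=\rho(u,P)$, $q=b(u,P)$, and
\[
b_c=-\frac1{\rho b},\qquad (\rho b)_c=-\frac{1-\mathrm{Ma}^2}{b},\qquad b_{cc}=-\frac{1-\mathrm{Ma}^2}{\rho^2b^3}.
\]
Since $|\nabla u|=\varrho q$, this gives \eqref{2-1} near every state $(s,c)=(u(x),P(x))$ with $x\in\overline D$.

Conservation of mass reads $\partial_\tau(\varrho q)=\varrho q\,\partial_n\theta$. So \eqref{2-8} is replaced by
\[
\partial_nP=\varrho q^2\,\partial_\tau\theta,\qquad (1-\mathrm{Ma}^2)\,\partial_\tau P=-\varrho q^2\,\partial_n\theta .
\]
As $\mathrm{Ma}<1$, the map $P+i\theta$ is locally quasiregular, and its Jacobian is positive where $\nabla\theta\ne0$. Hence the description of $\Gamma_c$, $X$ and $\phi$ in Proposition \ref{p-1} remains valid.

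For $c\in I$, every $s\in\phi(c,\SP)$ is the value of $u$ at a point of $\overline D$ where $P=c$. This is clear for interior levels, and follows for the wall levels by taking limits. So $b>0$ and $b_{cc}<0$ at all the states that occur in Steps 1--4, and we may take $I'=I$.

Finally, $\nabla\cdot(\varrho\,\mv\otimes\mv+P\,\mathrm{Id})=0$ says again that the form in \eqref{2-9} is closed. The proof of Theorem \ref{th1} now gives $u\circ g=u$ and $P\circ g=P$ for every isometry $g$ of $D$. The invariance of $S=S(u)$ and $\varrho=\rho(u,P)$ follows. \qed

\end{document}
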